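# The Nonlinear Jeans Criterion for a Magnetised Dust–Radiation Universe

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Einstein equations coupled to ideal magnetohydrodynamics for a tightly coupled mixture of dust and radiation on the three-torus, with no cosmological constant. The background is any expanding, non-tilted Bianchi I solution with a non-zero magnetic field of arbitrary strength. The perturbations have no symmetry and obey the full nonlinear equations. Leaving aside the exactly critical size, we prove that the background is asymptotically stable if and only if its longest late-time wavelength is below the *unmagnetised* Jeans length and its magnetic flux is Diophantine. Above that length, for almost every field direction, arbitrarily small perturbations reach a fixed density contrast, however strong the field. For a non-Diophantine flux, flux freezing obstructs relaxation whatever the size of the torus.

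## I. Introduction

Galaxies and clusters carry magnetic fields of microgauss strength [1]. If part of this magnetism is primordial, it was present while density fluctuations were growing. Its pressure and tension might then have changed the scale above which gravity overcomes the pressure of the plasma.

Tsagas and Barrow [2] and Tsagas and Maartens [3] developed the covariant linear theory of this problem. Hobbs and Dunsby [4], building on Bruni and Piotrkowska [5], recast it for a dust–radiation mixture as a dynamical system. For a weak field on a Friedmann background they found growing, overdamped and oscillating regimes, together with a constant mode. In their analysis growth begins at the wavelength

$$
\lambda_{EC}=\frac{8\pi}{3\sqrt3\,H_E}\,(1+3c_{aE}^2)^{1/2},\tag{1}
$$

where $H_E$ and $c_{aE}$ are the Hubble rate and Alfvén speed at matter–radiation equality.

The linear theory has also been developed with magnetic tension [6] and on Bianchi I backgrounds [7,8]. In Newtonian theory, Chandrasekhar and Fermi [9] showed that a uniform field changes the Jeans threshold only for wave vectors exactly perpendicular to it. Lattanzi, Carlevaro and Montani [10] obtained the same conclusion in an expanding universe.

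These results do not decide whether the linear threshold survives nonlinear effects, since an ideal plasma can form shocks and current sheets. The closest nonlinear result in general relativity is due to Bernhardt, Fajman and Wyatt [11], following numerical work by Fajman and Marshall [12]. They proved stability of the Einstein–de Sitter universe for unmagnetised polytropes of index $n>3$, and left $n=3$ open. At low density, a dust–radiation mixture has exactly this borderline index. Without gravity, Qiao, Wu, Xu and Zhai [13] proved stability for compressible ideal magnetohydrodynamics (MHD) with an imposed friction and a Diophantine field, a condition used earlier in [14,15].

Here we prove both sides of the Jeans criterion for the magnetised mixture of [4], without linearisation, symmetry or a weak-field assumption. We also determine exactly which field directions allow rapid relaxation to homogeneity. We know of no earlier nonlinear stability theorem for the Einstein–MHD equations in a decelerating universe without symmetry.

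Several tools are borrowed. The gauge is that of Andersson and Moncrief [16], and corrected energies are used as in [11,17]. The Hamiltonian and symmetric forms of the matter equations follow [18,19]. The use of small divisors to recover dissipation comes from [13–15], and the obstruction for non-Diophantine fields adapts an argument of Kolmogorov [20]. What makes them work together is a scaling in which all coupling between matter and geometry, apart from the Newtonian potential, enters the energy estimates with one small coefficient.

Sections II and III give the variables and exact equations, and Section IV treats the background. Sections V and VI estimate the geometry and the matter. The main theorem is stated and proved in Section VII, and Section VIII summarises it. The appendices deal with local existence and initial data.

## II. Defining Variables

### A. Spacetime splitting

We set $8\pi G$ and the speed of light to one. Space is $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$. Spatial integrals use the coordinate measure normalised to one, and $\bar f=\int f$. All solutions are smooth. With $\epsilon=e^{-\tau}$, we write the spacetime metric $\mathbf g$ as

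$$
ds^2=-\epsilon^{-6}N^2d\tau^2+\epsilon^{-4}g_{ij}(dx^i+X^id\tau)(dx^j+X^jd\tau),\qquad \mu=\sqrt{\det g}.\tag{2}
$$

The Einstein–de Sitter model has $N=1$, $X=0$ and constant $g$. Its scale factor is proportional to $e^{2\tau}$.

### B. Kinematic quantities

We use slices of constant mean curvature (CMC) and harmonic spatial coordinates. If $\Theta^i{}_j$ is the expansion tensor of the slices, the conditions are

$$
\Theta^i{}_j=\epsilon^3(2\delta^i_j+\Sigma^i{}_j),\qquad \Sigma^i{}_i=0,\qquad \partial_j(\mu g^{ij})=0,\qquad \bar X=0.\tag{3}
$$

Thus $H=2\epsilon^3$, $\Sigma$ is a normalised shear, and the scalar Laplacian is $\Delta_g=g^{pq}\partial_p\partial_q$. Appendix A shows that (3) can be imposed.

### C. The fluid and the electromagnetic field

As in [4], dust and radiation share a four-velocity $u^a$, perturbations are adiabatic, and the conductivity is infinite, so $F_{ab}u^b=0$. In terms of the dust density $\rho_d$ and a constant $\kappa>0$,

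$$
\begin{gathered}
\rho=\rho_d+3\kappa\rho_d^{4/3},\qquad p=\kappa\rho_d^{4/3},\\
T^{ab}=(\rho+p+B^2)u^au^b+(p+\tfrac12B^2)\mathbf g^{ab}-B^aB^b.
\end{gathered}\tag{4}
$$

Define

$$
D=\sqrt{-\mathbf g}\,\rho_du^0,\qquad \mathcal B=(F_{23},F_{31},F_{12}),\qquad v^i=\frac{u^i}{u^0},\qquad w=\frac{v+X}{N}.
$$

With inner products taken in $g$,

$$
\rho_d=\frac{\epsilon^6D}{\mu}\sqrt{1-\epsilon^2|w|^2},\qquad
B^2=\frac{\epsilon^8}{\mu^2}\Big[(1-\epsilon^2|w|^2)|\mathcal B|^2+\epsilon^2(w\cdot\mathcal B)^2\Big].\tag{5}
$$

## III. Equations

### A. Maxwell's equations and conservation of mass

The equations $dF=0$ and $\nabla_a(\rho_du^a)=0$ are

$$
\partial_\tau\mathcal B^i+\partial_j(\mathcal B^iv^j-\mathcal B^jv^i)=0,\qquad \partial_i\mathcal B^i=0,\qquad \partial_\tau D+\partial_i(Dv^i)=0.\tag{6}
$$

Hence the rest mass $\mathcal M=(2\pi)^3\bar D$ and the *flux* $\bar{\mathcal B}$ are conserved. Also, the vector field $\mathcal B/D$ is carried by the fluid flow from any slice to any other.

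### B. Conservation of momentum

By (5), the Lagrangian density $L=-\sqrt{-\mathbf g}\,(\rho+B^2/2)$ equals $\epsilon^{-1}N(\ell-\epsilon^{-2}D)$, where

$$
\ell=D\,\frac{1-\sqrt{1-\epsilon^2|w|^2}}{\epsilon^2}
-\frac{3\kappa D^{4/3}}{\mu^{1/3}}(1-\epsilon^2|w|^2)^{2/3}
-\frac{(1-\epsilon^2|w|^2)|\mathcal B|^2+\epsilon^2(w\cdot\mathcal B)^2}{2\mu}.\tag{7}
$$

This is smooth in $\epsilon^2$, including at $\epsilon=0$. Its Hessian in $w$ is positive at $w=0$. For small $w$ we may therefore use the variables

$$
M_i=\partial\ell/\partial w^i,\qquad U=(D,M,\mathcal B).
$$

The Legendre transform $e=M_iw^i-\ell$ is a smooth function of $(U,g,\epsilon^2)$, even in $M$, and

$$
e=\frac{|M|^2}{2D}+\frac{3\kappa D^{4/3}}{\mu^{1/3}}+\frac{|\mathcal B|^2}{2\mu}+O(\epsilon^2|M|^2).\tag{8}
$$

Its Hessian $e_{UU}$ is thus positive near $M=0$, for every $\epsilon$ and every field strength.

At fixed $D,v,\mathcal B$ one has $\partial L/\partial\mathbf g_{ab}=\frac12\sqrt{-\mathbf g}\,T^{ab}$. Under a Lie derivative along $\xi^i(\tau,x)\partial_i$, the terms containing derivatives of $\xi$ are

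$$
\begin{gathered}
\delta L=L\,\partial\cdot\xi,\qquad \delta D=D\,\partial\cdot\xi,\qquad
\delta\mathcal B=\mathcal B\,\partial\cdot\xi-\mathcal B\cdot\partial\xi,\\
\delta v=-\partial_\tau\xi-v\cdot\partial\xi,\qquad \delta\mathbf g_{ab}=2\mathbf g_{i(a}\partial_{b)}\xi^i.
\end{gathered}
$$

Comparing coefficients gives

$$
\sqrt{-\mathbf g}\,T^0{}_i=L_{v^i}=\epsilon^{-1}M_i,\qquad
\sqrt{-\mathbf g}\,T^j{}_i=L_{v^i}v^j+L_{\mathcal B^i}\mathcal B^j+\delta^j_i(L-DL_D-\mathcal B\cdot L_{\mathcal B}).
$$

Put $\mathcal H=N(\epsilon^{-2}D+e)-X^iM_i$ and $P=\partial\mathcal H/\partial U$. Then

$$
P=(P_D,v,P_{\mathcal B})=(-\epsilon L_D,\ v,\ -\epsilon L_{\mathcal B}).
$$

The momentum equation $\partial_a(\sqrt{-\mathbf g}\,T^a{}_i)=L_{\mathbf g_{ab}}\partial_i\mathbf g_{ab}$ becomes

$$
\partial_\tau M_i+M_i+\partial_j(M_iv^j)+M_j\partial_iv^j+D\partial_iP_D+\mathcal B^j(\partial_iP_{\mathcal B j}-\partial_jP_{\mathcal B i})=0.\tag{9}
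$$

Using $\partial_i\mathcal B^i=0$, we can combine (6) and (9) into

$$
\partial_\tau U+v^j\partial_jU+A^j(U)\,\partial_jP=-(0,M,0).\tag{10}
$$

The matrices $A^j$ are symmetric, since

$$
P'\cdot A^jP=v'^j(DP_D+M\cdot v+\mathcal B\cdot P_{\mathcal B})-\mathcal B^j\,v'\cdot P_{\mathcal B}+(P\leftrightarrow P').
$$

Consequently $e_{UU}$ symmetrises (10). No gauge condition has been used so far.

### C. Exact propagation equations for the geometry

Observers normal to the slices measure the energy density $\epsilon^6(D+\epsilon^2e)/\mu$, the momentum density $\epsilon^5M_i/\mu$, and the stress $\epsilon^8S^i{}_j$. Here $S^i{}_j=-2\mu^{-1}g_{jp}\,\partial e/\partial g_{ip}$ is smooth in $(U,g,\epsilon^2)$.

Substituting (2) and (3) into the $3+1$ Einstein equations gives

$$
(\partial_\tau-\mathcal L_X)g_{ij}=2N\Sigma_{ij}+4(N-1)g_{ij},\tag{11}
$$

$$
(\partial_\tau-\mathcal L_X)\Sigma^i{}_j=(3-6N)\Sigma^i{}_j+\big[\epsilon^{-2}(\nabla^i\nabla_jN-NR^i{}_j)+\epsilon^2NS^i{}_j\big]^{\rm TF},\tag{12}
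$$

where TF denotes the trace-free part. The constraints are

$$
\epsilon^{-2}R+24-|\Sigma|^2=\frac{2(D+\epsilon^2e)}{\mu},\qquad \nabla_j\Sigma^j{}_i=-\frac{\epsilon^2M_i}{\mu}.\tag{13}
$$

Raychaudhuri's equation determines the lapse:

$$
\epsilon^{-2}\Delta_gN=NV-18,\qquad V=12+|\Sigma|^2+\frac{D+\epsilon^2e}{2\mu}+\frac{\epsilon^2}{2}S^i{}_i.\tag{14}
$$

Equation (11) implies $(\partial_\tau-\mathcal L_X)(\mu g^{ij})=2\mu[(N-1)g^{ij}-N\Sigma^{ij}]$. Taking its coordinate divergence and using (3) and (13) gives the shift equation

$$
\Delta_gX^i=2(g^{ij}-\Sigma^{ij})\partial_jN+2N\Gamma^i_{pq}\Sigma^{pq}+2\epsilon^2NM^i/\mu,\tag{15}
$$

in which $\Delta_g$ acts on each component as a scalar.

## IV. The Background

A *background* is an expanding, non-tilted Bianchi I solution with $\bar D>0$ and $\bar{\mathcal B}\ne0$. Its initial shear and field strength are arbitrary, and the field need not lie along a shear eigenvector. Such models with a linear equation of state are studied in [21].

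**Lemma 1.** *Every background exists for all future time. As $\tau\to\infty$, $\Sigma\to0$ and $g\to g_\infty$, where $g_\infty$ is positive definite and $\bar D=12\sqrt{\det g_\infty}$.*

*Proof.* Let $h_{ij}$ be the physical spatial metric, $a=(\det h)^{1/6}$ and $\sigma^2=\frac12\sigma_{ij}\sigma^{ij}$. In proper time, the shear and induction equations give

$$
(\sigma^2)^{\cdot}=-6H\sigma^2-\sigma_{ij}B^iB^j,\qquad (\tfrac12B^2)^{\cdot}=-2HB^2+\sigma_{ij}B^iB^j.
$$

Hence $a^4(\sigma^2+B^2/2)$ does not increase. The Friedmann equation $3H^2=\rho+\sigma^2+B^2/2$ now shows that $H$ stays positive and that $H$ and $\sigma$ stay bounded. The solution is therefore global, with $a\to\infty$ and

$$
3H^2=\bar Da^{-3}(1+O(a^{-1})).
$$

Thus $\sigma/H=O(a^{-1/2})$. This is integrable in $\ln a$, so $a^{-2}h$ has a positive definite limit. Finally, $H=2\epsilon^3$ gives $12\epsilon^6a^3\to\bar D$. ∎

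For $m\in\mathbb Z^3\setminus\{0\}$, define

$$
k(m)^2=g_\infty^{ij}m_im_j,\qquad k_{\min}=\min_mk(m),\qquad c_0^2=\tfrac43\,12^{1/3}\kappa,\qquad k_J=\frac{\sqrt6}{c_0}.\tag{16}
$$

Also put $\beta=\sqrt{12}\,\bar{\mathcal B}/\bar D$. At late times the sound and Alfvén speeds are asymptotic to $\epsilon c_0$ and $\epsilon|\beta|$. The wavenumber $k_J$ corresponds to the physical length

$$
\lambda_J=2\pi\sqrt{8\kappa/3}\;\rho_d^{-1/3}.\tag{17}
$$

At equality, (17) is the value of (1) for $c_{aE}=0$.

## V. Estimation Scheme

### A. The smallness parameter

Let $\|\cdot\|_l$ be the $H^l$ norm. Write $f_\alpha=\partial^\alpha f$ and

$$
[f]_l^2=\sum_{1\le|\alpha|\le l}\|f_\alpha\|_0^2\simeq\|f-\bar f\|_l^2.
$$

The shear is always differentiated and averaged with mixed indices. For $l\ge3$, set

$$
\mathcal G_l=[\Sigma]_l+\epsilon^{-1}[\partial g]_l,\qquad
\mathcal I_l=[U]_l+\mathcal G_l,\qquad
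\omega=\epsilon+|\bar\Sigma|+|\bar M|+\mathcal I_3.\tag{18}
$$

The norms $\mathcal I_l$ measure inhomogeneity. On a background they vanish, and $\omega\to0$ by Lemma 1.

In Sections V and VI we assume:

> **(H)** $\omega$ is sufficiently small, and $(\bar g,\bar D,\bar{\mathcal B})$ lies in a fixed small compact neighbourhood of its limiting background value.

Constants in $\lesssim$ and $O(\cdot)$ may depend on that neighbourhood and on $l$, but not on $\tau$. The smallness required of $\omega$ will be independent of $l$. We write $O_l(x)$ for a term with $H^l$ norm at most $Cx$.

Sobolev embedding gives

$$
|U-(\bar D,0,\bar{\mathcal B})|_{C^1}+|\Sigma|_{C^1}+\epsilon^{-1}|g-\bar g|_{C^2}\lesssim\omega.
$$

We use the Moser inequalities [22]:

$$
\begin{gathered}
[fh]_l\lesssim|f|_\infty[h]_l+[f]_l|h|_\infty,\qquad [\Phi(f)]_l\lesssim[f]_l,\\
\|\partial^\alpha(f\partial h)-f\partial h_\alpha\|_0\lesssim|\partial f|_\infty[h]_l+[f]_l|\partial h|_\infty .
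\end{gathered}\tag{19}
$$

Here $|\alpha|\le l$, and $\Phi$ is smooth on a neighbourhood of a fixed compact set containing the range of $f$.

### B. Lapse and shift

Put $\phi=\epsilon^{-2}(N-\bar N)$. Let the Newtonian potential $\varphi$ be the zero-mean solution of

$$
\Delta_{\bar g}\varphi=6(D-\bar D)/\bar D.
$$

**Lemma 2.** *Under (H),*

$$
|D/\mu-12|_\infty+|N-1|_\infty\lesssim\omega,\quad
\|\phi\|_{l+2}\lesssim\mathcal I_l,\quad
\|\phi-\varphi\|_{l+2}\lesssim\omega\mathcal I_l,\quad
\|X\|_{l+2}\lesssim\epsilon\omega\mathcal I_l.\tag{20}
$$

*Proof.* Multiply the first constraint in (13) by $\mu$ and integrate. Since $\mu R$ is a divergence plus terms quadratic in $\partial g$, we get $\bar D=12\bar\mu+O(\omega^2)$. Hence $D/\mu=12+O(\omega)$ and $V=18+O(\omega)$. The maximum principle applied to (14) gives $N=1+O(\omega)$.

For $\bar f=0$, differentiating $\Delta_gf$ and comparing its principal part with $\Delta_{\bar g}$ gives

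$$
\|f\|_{l+2}\lesssim[\Delta_gf]_l+\epsilon\omega\|f\|_{l+1}+\epsilon\mathcal I_l\|f\|_5.\tag{21}
$$

By (14) and (19), $[\Delta_g\phi]_l\lesssim\mathcal I_l+\epsilon^2\|\phi\|_l$. For $l=3$, the terms containing $\phi$ on the right of (21) are absorbed because $\omega$ is small. For larger $l$, interpolation between $H^5$ and $H^{l+2}$ absorbs them without further smallness. This bounds $\phi$.

Up to a constant,

$$
\Delta_{\bar g}(\phi-\varphi)=(N-1)V+(V-6D/\bar D)+(\Delta_{\bar g}-\Delta_g)\phi.
$$

Each term on the right has $[\,\cdot\,]_l\lesssim\omega\mathcal I_l$, which bounds $\phi-\varphi$.

Finally, use $\partial N=\epsilon^2\partial\phi$ and $\|\Gamma\|_l\lesssim\epsilon\mathcal I_l$ in (15). They give $[\Delta_gX]_l\lesssim\epsilon\omega\mathcal I_l$, and (21) applies as before. ∎

It follows from (10), (11) and (20) that $|\partial_\tau g|_\infty+|\partial_\tau U|_\infty+|v|_{C^1}\lesssim\omega$.

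### C. The gravitational energy

Using $g$ to move and contract indices after differentiation, define

$$
E^{\rm g}_l=\sum_{1\le|\alpha|\le l}\int\Big(|\Sigma_\alpha|^2+\tfrac14\epsilon^{-2}|\partial g_\alpha|^2+2\langle\Sigma_\alpha,g_\alpha\rangle\Big).\tag{22}
$$

By Poincaré's inequality, the last term is $O(\epsilon)$ times the first two. Thus $E^{\rm g}_l\simeq\mathcal G_l^2$.

**Lemma 3.** *Under (H), $\ \partial_\tau E^{\rm g}_l=-2E^{\rm g}_l+O(\omega\mathcal I_l^2)$.*

*Proof.* In harmonic coordinates, $R_{ij}=-\frac12\Delta_gg_{ij}$ plus terms quadratic in $\partial g$. Differentiating (11) and (12), and applying (19) and (20), gives

$$
\begin{aligned}
(\partial_\tau-X\cdot\partial)g_\alpha&=2N\Sigma_\alpha+O_1(\epsilon\omega\mathcal I_l),\\
(\partial_\tau-X\cdot\partial)\Sigma_\alpha&=-3\Sigma_\alpha+\tfrac12\epsilon^{-2}N\Delta_gg_\alpha+\partial\partial\phi_\alpha+t_\alpha\,{\rm Id}+O_0(\omega\mathcal I_l),
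\end{aligned}\tag{23}
$$

where $t=\frac13(\epsilon^{-2}NR-\Delta_g\phi)$. Every remainder with a factor $\epsilon^{-2}$ contains two differentiated factors of $g$ or $N$, each of which supplies a factor $\epsilon$. The Hamiltonian constraint gives $[t]_l\lesssim\mathcal I_l$.

Now differentiate (22). Transport terms and derivatives of the contracting metric contribute $O(\omega\mathcal I_l^2)$.

In the first two terms of (22), the principal parts cancel after integration by parts. The term $t_\alpha\,{\rm Id}$ drops out because $\Sigma_\alpha$ is trace-free. For the Hessian term, integration by parts and the momentum constraint give

$$
\Big|\int\langle\Sigma_\alpha,\partial\partial\phi_\alpha\rangle\Big|
\lesssim\big([\partial_i\Sigma^i{}_j]_l+\epsilon\mathcal I_l\big)\|\phi\|_{l+1}\lesssim\epsilon\mathcal I_l^2.
$$

Up to the stated error, these two terms therefore contribute

$$
\int\big(-6|\Sigma_\alpha|^2+\tfrac12\epsilon^{-2}|\partial g_\alpha|^2\big).
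$$

The cross term contributes $\int(4|\Sigma_\alpha|^2-\epsilon^{-2}|\partial g_\alpha|^2)$ up to the same error, because its remaining terms are paired with $g_\alpha=O_0(\epsilon\mathcal I_l)$ or already carry a factor $\omega$. Adding the contributions proves the lemma. ∎

## VI. Linear Equations and Their Remainders

### A. Propagation equations

Lemma 2 and the definition of $P$ give

$$
\partial_jP=Ne_{UU}\partial_jU+(\partial_j\varphi,0,0)+O_l(\omega\mathcal I_l),\qquad
e_{UU}=\bar D^{-1}{\rm diag}(c_0^2,\bar g^{-1},12\bar g)+O(\omega).\tag{24}
$$

From now on, indices are moved with $\bar g$. Equations (10), (19) and (24) imply

$$
\begin{aligned}
\partial_\tau D&=-\partial_iM^i+O_{l-1}(\omega\mathcal I_l),\\
\partial_\tau M_i&=-M_i+f_i+O_{l-1}(\omega\mathcal I_l),\\
\partial_\tau\mathcal B^i&=\bar D^{-1}(\bar{\mathcal B}^j\partial_jM^i-\bar{\mathcal B}^i\partial_jM^j)+O_{l-1}(\omega\mathcal I_l),
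\end{aligned}\tag{25}
$$

where the linear force is

$$
f_i=-\partial_i\big(c_0^2D+\bar D\varphi+12\bar D^{-1}\bar{\mathcal B}\cdot\mathcal B\big)+12\bar D^{-1}\bar{\mathcal B}^j\partial_j\mathcal B_i.
$$

The remainders in (25) lose a derivative. We therefore build the top-order energy from the exact symmetriser:

$$
E^{\rm m}_l=\sum_{1\le|\alpha|\le l}\int\big(U_\alpha\cdot e_{UU}U_\alpha+D_\alpha\varphi_\alpha\big).
$$

Let a subscript $m$ denote a Fourier coefficient, and put $\varpi_l(m)=\sum_{1\le|\alpha|\le l}m^{2\alpha}$. By (24),

$$
\begin{gathered}
E^{\rm m}_l=\sum_{m\ne0}\varpi_l(m)Q_m+O(\omega[U]_l^2),\\
\bar DQ_m=\Big(c_0^2-\frac6{|m|_{\bar g}^2}\Big)|D_m|^2+|M_m|^2+12|\mathcal B_m|^2.
\end{gathered}\tag{26}
$$

The constant in this error is independent of $l$.

**Lemma 4.** *Under (H), for every $l\ge3$ and each fixed $m\neq0$,*

$$
\partial_\tau E^{\rm m}_l=-\frac2{\bar D}\sum_{m'\ne0}\varpi_l(m')|M_{m'}|^2+O(\omega\mathcal I_l^2),\qquad
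\partial_\tau Q_m=-\frac2{\bar D}|M_m|^2+O(\omega\mathcal I_3^2).\tag{27}
$$

*Proof.* Differentiate (10) and use (19) and (24):

$$
\partial_\tau U_\alpha+v^j\partial_jU_\alpha+NA^je_{UU}\partial_jU_\alpha
=-(0,M_\alpha+\bar D\,\partial\varphi_\alpha,0)+O_0(\omega\mathcal I_l).
$$

Pair this with $2e_{UU}U_\alpha$. The matrix $e_{UU}A^je_{UU}$ is symmetric, and the coefficient derivatives that arise are $O(\omega)$. Hence

$$
\partial_\tau\int U_\alpha\cdot e_{UU}U_\alpha
=-\frac2{\bar D}\int|M_\alpha|^2-2\int M_\alpha^i\partial_i\varphi_\alpha+O(\omega\mathcal I_l^2).
$$

The map $D\mapsto\varphi$ is self-adjoint and gains two derivatives, and $\partial_\tau\bar g=O(\omega)$. The first equation of (25) therefore gives

$$
\partial_\tau\int D_\alpha\varphi_\alpha=2\int M_\alpha^i\partial_i\varphi_\alpha+O(\omega\mathcal I_l^2).
$$

Adding proves the first identity. The second follows by inserting the $m$th Fourier coefficient of (25) into $Q_m$. ∎

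### B. Mean values and continuation

**Lemma 5.** *If (H) holds on $[\tau_0,\tau_1)$, then on that interval*

$$
\sup\omega+\int\omega\,d\tau+\sup|\bar g-\bar g(\tau_0)|
\lesssim\omega(\tau_0)+\sup\mathcal I_3+\int\mathcal I_3\,d\tau.\tag{28}
$$

*If $\tau_1$ is finite, the solution extends beyond $\tau_1$ in the gauge (3).*

*Proof.* Average (12), integrating its second-derivative terms by parts, and average the momentum equation in (25). This gives

$$
\partial_\tau\bar\Sigma=-3\bar\Sigma+O(\omega^2),\qquad \partial_\tau\bar M=-\bar M+O(\omega^2).
$$

Thus $y=\epsilon+|\bar\Sigma|+|\bar M|$ satisfies

$$
\partial_\tau y\le-y+C\omega^2\le-\tfrac12y+\tfrac12\mathcal I_3.\tag{29}
$$

Together with $\partial_\tau\bar g=O(\omega)$, this proves (28).

For large $C$, the quantity $E^{\rm g}_l+E^{\rm m}_l+C[D]_{l-1}^2$ is equivalent to $\mathcal I_l^2$, and its derivative is at most a constant times $\mathcal I_l^2$. Every $\mathcal I_l$ is therefore bounded on finite intervals. By (10)–(12) and (20), the data converge smoothly at $\tau_1$, and Appendix A extends the solution. ∎

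### C. The limiting linear system

Drop the remainders in (25) and put $\bar g=g_\infty$. Call the resulting linear operator $\mathsf L$. A displacement $\xi$ produces the perturbation

$$
\delta U=\big(-\bar D\,\partial\cdot\xi,\ \bar D\,\partial_\tau\xi,\ \bar{\mathcal B}\cdot\partial\xi-\bar{\mathcal B}\,\partial\cdot\xi\big).\tag{30}
$$

For a single wave vector $m$, this solves the linear system when

$$
\partial_\tau^2\xi+\partial_\tau\xi+W\xi=0,
$$

where $W$ is the symmetric matrix with quadratic form

$$
\xi\cdot W\xi=(c_0^2-6/k^2)(m\cdot\xi)^2+|(\beta\cdot m)\xi-(m\cdot\xi)\beta|^2.
$$

One eigenvalue of $W$ is $(\beta\cdot m)^2$. The other two solve the Chandrasekhar–Fermi relation [9]

$$
\nu^2-\big[(c_0^2+|\beta|^2)k^2-6\big]\nu+(\beta\cdot m)^2(c_0^2k^2-6)=0.
$$

The corresponding growth rates in $\tau$ are $-\frac12\pm\sqrt{\frac14-\nu}$. There is a growing mode exactly when

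$$
\big(k<k_J\ \text{ and }\ \bar{\mathcal B}\cdot m\ne0\big)\qquad\text{or}\qquad (c_0^2+|\beta|^2)k^2<6.\tag{31}
$$

Any solution that decays exponentially as $\tau\to-\infty$ has the form (30), with $\xi=\bar D^{-1}\int_{-\infty}^\tau M\,d\tau'$. Moreover, $W$ is non-negative on the plane $m\cdot\xi=0$. For each $m$, the unstable subspace therefore has complex dimension at most one, and its non-zero elements have $D_m\ne0$.

## VII. Dynamical Systems Analysis

### A. The criterion

The flux is *Diophantine* if, for some $\gamma>0$ and some positive integer $r$,

$$
|\bar{\mathcal B}\cdot m|\ge\gamma|m|^{-r}\qquad\text{for all }m\in\mathbb Z^3\setminus\{0\}.\tag{32}
$$

Almost every direction has this property with $r=3$. The flux is *resonant* if $\bar{\mathcal B}\cdot m=0$ for some $m\ne0$.

A solution *relaxes* if it is future causally geodesically complete and has the form (2)–(3) for all large $\tau$, with

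$$
g-g_*,\quad N-1,\quad X,\quad\Sigma,\quad v,\quad D-\bar D,\quad\mathcal B-\bar{\mathcal B}\ =\ O(\tau^{-j})
$$

in every $C^l$ and for every $j$. Here $g_*$ is some constant metric.

The *density contrast* of a slice is $\max\rho_d/\min\rho_d-1$. A background is *asymptotically stable* if all sufficiently close data with the same flux relax, and their density contrast tends to zero with the perturbation, uniformly on the CMC slices after some fixed time. Data always satisfy the constraints, and closeness refers to the $C^\infty$ topology.

**Theorem.** *Fix any background, and any of its homogeneous slices as the initial slice.*

1. *Suppose some $m$ satisfies (31). There is a $\delta_*>0$ such that every neighbourhood of the background data contains data, with the same mass and flux, whose development has a CMC slice of density contrast at least $\delta_*$. Such slices occur arbitrarily late.*
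2. *Suppose $k_{\min}>k_J$ and (32) holds. Then the background is asymptotically stable. The conclusion also holds for perturbations of the flux that preserve (32).*
3. *Suppose the flux is not Diophantine. Then every neighbourhood of the background data contains data, with the same mass and flux, whose development does not relax.*

*Consequently, if $k_{\min}\ne k_J$, the background is asymptotically stable if and only if $k_{\min}>k_J$ and its flux is Diophantine.*

The last assertion follows from the three parts, because a Diophantine flux is non-resonant. By Appendix A, small perturbations can be transferred in either direction across any finite time interval. It therefore suffices to prove each part for data on one fixed late slice $\tau=\tau_0$. This step and Lemma 1 account for the radiation era and for any early period of large shear or strong field.

### B. Region 1: large wavelengths

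The set $\Lambda=\{m\ne0:k(m)\le k_J\}$ is finite. Consider real perturbations with frequencies in $\Lambda$ and divergence-free magnetic part. Split this space as $\mathcal V_+\oplus\mathcal V_-$, according to whether the eigenvalues of $\mathsf L$ have positive or non-positive real part. By (31), $\mathcal V_+\ne0$.

There are $\eta>0$ and inner products on these spaces such that

$$
\langle\mathsf Lu,u\rangle\ge2\eta|u|^2\ \text{ on }\mathcal V_+,\qquad
\langle\mathsf Lu,u\rangle\le\eta|u|^2\ \text{ on }\mathcal V_-.
$$

Let $U_\pm$ be the corresponding components of the nonlinear solution, and set

$$
Z=|U_+|^2,\qquad
Y=|U_-|^2+E^{\rm g}_3+E^{\rm m}_3-\sum_{m\in\Lambda}\varpi_3(m)Q_m,\qquad
\omega_1=\omega+|\bar g-g_\infty|.
$$

For small $\omega_1$, the forms $Q_m$ with $m\notin\Lambda$ are uniformly positive. Hence $Y+Z\simeq\mathcal I_3^2$ and $|U_-|^2\le Y+C\omega\mathcal I_3^2$. Equation (25) and Lemmas 3 and 4 give

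$$
\partial_\tau Z\ge4\eta Z-C\omega_1(Y+Z),\qquad
\partial_\tau Y\le2\eta Y+C\omega_1(Y+Z).\tag{33}
$$

Choose a real plane wave $\xi$ along an eigenvector of $W$ with negative eigenvalue. Let $(D^*,0,\mathcal B^*)$ be the perturbation (30) with $\partial_\tau\xi=0$. A displacement released from rest contains the growing mode, so its projection on $\mathcal V_+$ is non-zero. Appendix B supplies exact data with this profile and small amplitude $z$. They satisfy

$$
Z(\tau_0)\simeq z^2,\qquad Y(\tau_0)\le KZ(\tau_0),
$$

where $K\ge1$ is independent of large $\tau_0$, provided $z$ is small enough in terms of $\tau_0$.

Fix a small $\theta\in(0,1)$. Choose $\delta\le\theta$ so small that $\omega_1\le\delta$ implies (H) and $C\delta(1+K)^2\le\eta\theta$. Wherever $Y\ge0$, (33) gives

$$
\partial_\tau(Y/Z)\le-2\eta\,Y/Z+C\omega_1(1+Y/Z)^2.
$$

As long as $\omega_1\le\delta$, it follows that

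$$
Y/Z\le\max\{\theta,Ke^{-\eta(\tau-\tau_0)}\},\qquad 3\eta Z\le\partial_\tau Z\lesssim Z.\tag{34}
$$

Since $Z$ grows exponentially, both $\sup\mathcal I_3$ and $\int\mathcal I_3\,d\tau$ up to time $\tau$ are $O(\sqrt{Z(\tau)})$. Lemma 5 then gives

$$
\omega_1(\tau)\lesssim\omega_1(\tau_0)+\sqrt{Z(\tau)}.
$$

Choose $z_*$ small and $\tau_0$ large, both independently of $z$, so that this bound keeps $\omega_1\le\delta/2$ while $Z\le z_*^2$. By continuity and Lemma 5, the solution exists until $Z=z_*^2$. By (34), that time is finite and tends to infinity as $z\to0$.

For small $z$, at that time $|U_-|\lesssim\sqrt\theta\,z_*$ and $\mathcal I_3\lesssim z_*$. Section VI C shows that the density component is injective on $\mathcal V_+$. If $\theta$ was chosen small enough, we therefore have $\|D-\bar D\|_0\gtrsim z_*$.

The factor relating $D$ to $\rho_d$ in (5) has relative spatial variation $O(\epsilon z_*)$. The density contrast is thus at least a fixed multiple of $z_*$. This proves part 1. ∎

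### C. Region 2: small wavelengths and Diophantine flux

Now $E^{\rm m}_l\simeq[U]_l^2$ for $\bar g$ near $g_\infty$, by (26). Lemma 4 damps only the momentum. To reach the other variables, define

$$
J_l=-\sum_{|\alpha|\le l-1}\int M_\alpha\cdot f_\alpha.
$$

Since $\bar f=0$, we have $|J_l|\lesssim[U]_l^2$. Equation (25) gives $\|\partial_\tau f\|_{l-2}\lesssim[M]_l+\omega\mathcal I_l$. One integration by parts and Young's inequality yield

$$
\partial_\tau J_l\le-C^{-1}\|f\|_{l-1}^2+C[M]_l^2+C\omega\mathcal I_l^2.\tag{35}
$$

Because $m\cdot\mathcal B_m=0$, the part of $f_m$ orthogonal to $m$ is $12i\bar D^{-1}(\bar{\mathcal B}\cdot m)\mathcal B_m$. By (32),

$$
|\mathcal B_m|\lesssim|m|^r|f_m|.
$$

The factor $c_0^2-6/|m|_{\bar g}^2$ is uniformly positive, so the part parallel to $m$ gives $|D_m|\lesssim|f_m|+|\mathcal B_m|$. With $d=r+1$, we conclude that

$$
[D]_{l-d}+[\mathcal B]_{l-d}\lesssim\|f\|_{l-1}.
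$$

For $l\ge d+3$, put $E_l=E^{\rm g}_l+E^{\rm m}_l+\theta_lJ_l$ with $\theta_l>0$ small. Lemmas 3 and 4 and inequality (35) give

$$
E_l\simeq\mathcal I_l^2,\qquad \partial_\tau E_l\le-C^{-1}\mathcal I_{l-d}^2+C\omega E_l.\tag{36}
$$

Assume on an interval starting at $\tau_0$ that

$$
\sup\omega+\int\omega\,d\tau+\sup|\bar g-g_\infty|\le\delta,\tag{37}
$$

where $\delta$ is small enough for (36) to hold. Write $\langle\tau\rangle=1+\tau-\tau_0$. We claim that, for every $l\ge d+3$ and integer $j\ge0$,

$$
\sup\langle\tau\rangle^j\mathcal I_l^2+\int\langle\tau\rangle^j\mathcal I_{l-d}^2\,d\tau\lesssim\mathcal I_{l+jd}(\tau_0)^2.\tag{38}
$$

For $j=0$ this is Gronwall's inequality. For $j\ge1$, multiply (36) by $\langle\tau\rangle^j$. The extra term $j\langle\tau\rangle^{j-1}E_l$ is integrable by the case $(j-1,l+d)$, and Gronwall's inequality applies again.

Take $l=d+3$ and $j=2$. The Cauchy–Schwarz inequality gives

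$$
\sup\mathcal I_3+\int\mathcal I_3\,d\tau\lesssim\mathcal I_{3r+6}(\tau_0).
$$

By Lemma 5, the left side of (37) is at most

$$
C\big(\omega(\tau_0)+|\bar g(\tau_0)-g_\infty|+\mathcal I_{3r+6}(\tau_0)\big).
$$

This is below $\delta/2$ if we first take $\tau_0$ large and then take the data close to the background. By continuity and Lemma 5, the solution is global and (37) holds for all time.

Estimate (38) makes every $\mathcal I_l$ decay faster than any power of $\tau$, and (29) does the same for $\omega$. Since $\partial_\tau\bar g=O(\omega)$, the metric converges at this rate. Lemma 2 and $v=Ne_M-X$ give the remaining decay statements. The density contrast is $O(\mathcal I_3)$, and so is uniformly $O(\mathcal I_{3r+6}(\tau_0))$.

It remains to prove completeness. Let a causal geodesic have energy $\mathcal E$ and velocity $\vartheta$ relative to the slices, so that $\vartheta$ has physical length at most one. The geodesic equation gives

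$$
\frac{d\ln\mathcal E}{d\tau}=-\epsilon^{-3}\big(N\Theta_{ij}\vartheta^i\vartheta^j+\vartheta^i\partial_iN\big)\le C\epsilon|\partial\phi|_\infty,
$$

because $\Theta_{ij}$ is positive. Thus $\mathcal E$ is bounded above, and the affine length $\int\epsilon^{-3}N\mathcal E^{-1}d\tau$ diverges. This proves part 2. ∎

### D. Region 3: non-Diophantine flux

If (32) fails for all $\gamma$ and $r$, there are wave vectors with

$$
|m_{j+1}|\ge2|m_j|,\qquad |\bar{\mathcal B}\cdot m_j|\le|m_j|^{-2j}.
$$

For a resonant flux, take multiples of one resonant vector. The function

$$
q(x)=\sum_{j\ge1}|m_j|^{-j}\cos(m_j\cdot x)
$$

is smooth. Appendix B gives data with $D=\bar D(1+zq)$ and $\mathcal B=\bar{\mathcal B}$ for all small $z>0$.

Suppose their development relaxes. Let $\chi_\tau$ be the fluid flow from the initial slice, with coordinates chosen so that it is homotopic to the identity. Since $v$ is integrable in $C^1$, the maps $\chi_\tau$ converge in $C^1$ to $x+\zeta(x)$, with $\zeta$ periodic. Flux freezing states that

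$$
\frac{\bar{\mathcal B}\cdot\partial\chi_\tau}{\bar D(1+zq)}=\frac{\mathcal B}{D}(\tau)\circ\chi_\tau.
$$

In the limit, $\bar{\mathcal B}\cdot\partial\zeta=zq\,\bar{\mathcal B}$. Taking Fourier coefficients gives

$$
|m_j|^{-2j}|\zeta_{m_j}|\ge\tfrac12z|\bar{\mathcal B}|\,|m_j|^{-j}.
$$

This is impossible, since the Fourier coefficients of $\zeta$ are bounded. Part 3 follows. ∎

For a resonant flux, convergence fails at every rate. Take instead $q=\cos(m\cdot x)$ with $\bar{\mathcal B}\cdot m=0$. On the covering space, the initial field $\mathcal B/D$ has integral curves with mean velocities $\bar{\mathcal B}/[\bar D(1\pm z)]$. Each $\chi_\tau$ differs from the identity by a bounded function, so it preserves these mean velocities. They therefore lie in the convex hull of the range of $\mathcal B/D$ at every time. Hence

$$
\operatorname{diam}\big\{(\mathcal B/D)(\tau,x):x\in\mathbb T^3\big\}\ge2z|\bar{\mathcal B}|/\bar D\tag{39}
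$$

for as long as the solution exists. This is a nonlinear counterpart of the constant mode in [4]. Part 2 shows that no such mode survives below the Jeans length when the flux is Diophantine.

### E. Magnetised Jeans length

For almost every field direction, the theorem places the nonlinear threshold exactly at (17). The magnetic factor in (1) is absent. Matter can move along the field lines without magnetic resistance: for $\xi$ parallel to $\beta$, the magnetic term in $W$ vanishes. The scalar equations leading to (1) contain no angle between the wave vector and the field, so they do not distinguish this motion.

The field does affect the expansion history, and hence the limiting shape $g_\infty$ of the torus. One consequence of the theorem is independent even of this. Define the Jeans mass

$$
\mathcal M_J=\rho_d\lambda_J^3=(2\pi)^3(8\kappa/3)^{3/2}.
$$

**Corollary.** *Every background with non-resonant flux and rest mass $\mathcal M>\sqrt2\,\mathcal M_J$ is unstable in the sense of part 1, whatever its field strength, shear and shape.*

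*Proof.* A three-dimensional lattice of unit covolume contains a non-zero vector of length at most $2^{1/6}$ [23]. Hence $k_{\min}^3\le\sqrt2/\sqrt{\det g_\infty}$. By Lemma 1,

$$
(k_{\min}/k_J)^3\le\sqrt2\,\mathcal M_J/\mathcal M<1,
$$

so (31) holds. ∎

## VIII. Summary

For a magnetised dust–radiation universe on $\mathbb T^3$, the full Einstein–MHD equations give three kinds of behaviour near a homogeneous solution:

- **Longest wavelength above $\lambda_J$, non-resonant flux.** Arbitrarily small perturbations reach a fixed density contrast at every field strength.
- **Longest wavelength below $\lambda_J$, Diophantine flux.** All small perturbations with that flux remain smooth and are future geodesically complete. They approach an Einstein–de Sitter universe faster than any inverse power of $\ln a$.
- **Non-Diophantine flux.** Some arbitrarily small perturbations fail to relax at this rate. For a resonant flux they retain the permanent inhomogeneity (39).

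The case $k_{\min}=k_J$ with Diophantine flux remains open. The instability is followed only to a fixed small contrast, so collapse is not proved. As in [4], the model keeps dust and radiation tightly coupled for all time and contains no separate dark matter component.

## Appendix A: Local Existence and the Gauge

We use the standard theorem for quasilinear symmetric hyperbolic systems on a torus [22,24]. Smooth data have a unique smooth local solution. If one solution exists on a compact time interval, nearby data have solutions on that interval, and these depend continuously on the data.

In wave-map gauge relative to a reference metric, the reduced Einstein equations are quasilinear wave equations [25]. Their matter source contains no derivative of $U$. Equation (10), multiplied by $e_{UU}$, is symmetric hyperbolic for small $M$ and contains at most first derivatives of $\mathbf g$. The theorem therefore applies to the coupled system. Since $dp/d\rho<1/3$, the MHD characteristic speeds are causal [19], and developments are unique in the usual geometric sense.

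Equation (10) implies

$$
\partial_\tau(\partial\cdot\mathcal B)+\partial_j(v^j\,\partial\cdot\mathcal B)=0,
$$

so the magnetic constraint propagates. Equations (6) and (9) then hold. They give $u_b\nabla_aT^{ab}=0$ and $\nabla_aT^a{}_i=0$ respectively, and hence $\nabla_aT^{ab}=0$. The Bianchi identities propagate the wave gauge and the Einstein constraints. This gives local existence, and Cauchy stability around any background on compact intervals in both time directions.

For the matter (4), $\mathbf R_{ab}n^an^b>0$ for every unit timelike vector $n$. The linearised mean curvature operator of a slice is, up to sign,

$$
-\Delta+|\Theta|^2+\mathbf R_{ab}n^an^b,
$$

and is therefore invertible. By the implicit function theorem, a CMC slice persists under small changes of the spacetime and belongs to a local CMC foliation. The same positivity makes a compact Cauchy slice of given constant mean curvature unique [26].

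On each slice, harmonic coordinates are obtained from the linear equations $\Delta_g(x^i+\zeta^i)=0$ with $\zeta$ periodic. These define a diffeomorphism when the original coordinates are close to harmonic. A time-dependent translation then sets $\bar X=0$. This establishes (3) locally.

## Appendix B: Initial Data

Let $(g^0,\Sigma^0)$ be the background data at $\tau_0$, and put $\mu_0=\sqrt{\det g^0}$. Let $D^*$ and $\mathcal B^*$ be smooth with zero mean and $\partial\cdot\mathcal B^*=0$. Set

$$
U=(\bar D+zD^*,\,0,\,\bar{\mathcal B}+z\mathcal B^*),\qquad g=\psi^4g^0,\qquad \Sigma^i{}_j=\psi^{-6}(\Sigma^0)^i{}_j.
$$

The momentum constraint holds by conformal covariance of the divergence of a symmetric trace-free tensor. With norms taken in $g^0$, the Hamiltonian constraint is

$$
-8\epsilon^{-2}\psi^{-5}\Delta_{g^0}\psi+24
=\psi^{-12}|\Sigma^0|^2+\frac{2D}{\mu_0}\psi^{-6}
+\epsilon^2\psi^{-8}\Big[6\kappa\Big(\frac D{\mu_0}\Big)^{4/3}+\frac{|\mathcal B|^2}{\mu_0^2}\Big].
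$$

It is satisfied at $(z,\psi)=(0,1)$. Its linearisation in $\psi$ there is $-8\epsilon^{-2}\Delta_{g^0}$ plus a positive constant, which is invertible. The implicit function theorem and elliptic regularity give smooth solutions

$$
\psi=1+z\psi_1+O(z^2),
$$

where the last constant may depend on $\tau_0$. The source for $\psi_1$ has zero mean and is bounded uniformly for large $\tau_0$. Hence $\|\psi_1\|_l\lesssim\epsilon^2$ for every $l$.

The change to harmonic coordinates is accordingly $x\mapsto x+O(z\epsilon^2)+O(z^2)$. It preserves the mass and flux. For $z$ sufficiently small in terms of $\tau_0$, the transformed data satisfy

$$
[U-z(D^*,0,\mathcal B^*)]_3\lesssim z\epsilon^2,\qquad \mathcal G_3\lesssim z\epsilon,
$$

with constants independent of large $\tau_0$. These are the bounds used in Section VII B. As $z\to0$, the data converge smoothly to the background.
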